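# Free Burnside groups of large odd exponent: dimension two, rapid decay and the Baum–Connes conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge2$ and every sufficiently large odd $n$, we prove that the free Burnside group $B(m,n)$ has asymptotic and Assouad–Nagata dimension $2$, has the rapid decay property, and satisfies the Baum–Connes conjecture.

## 1. Introduction

### Previous results

Valette's 2026 course [V, §2] records that neither injectivity nor surjectivity of the Baum–Connes assembly map is known for infinite free Burnside groups. The closest results are the following.

- Direct limits of hyperbolic groups satisfy the Bost conjecture, the $\ell^1$ analogue of Baum–Connes (Bartels–Echterhoff–Lück [BEL]).
- The assembly map of a lacunary hyperbolic group is injective. It is bijective if the group also has rapid decay and fast-growing injectivity radii (Alekseev–Finn-Sell [AF]). Infinite Burnside groups satisfy a law, so they are not lacunary hyperbolic [DS].
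- Finitely generated $C'(1/6)$ groups have Assouad–Nagata dimension at most $2$ (Sledd [Sl]). They have rapid decay by Arzhantseva–Druţu [AD] in the $C'(1/10)$ case, and by Bodart–Osin in general (see [AF, §1]).
- An infinite finitely generated *amenable* torsion group has infinite Assouad–Nagata dimension (Erschler–Mitrofanov [EM]). They leave open whether amenability is needed.

### New results

The *$r$-components* of a metric space are the classes of points joined by chains with steps at most $r$. A group has *asymptotic dimension* at most $k$ if, for each $r\ge1$, it has a colouring in $k+1$ colours whose monochromatic $r$-components have uniformly bounded diameter. It has *Assouad–Nagata dimension* at most $k$ if this bound can be taken linear in $r$. It has *rapid decay* if $\|f\|_{C_r^*}\le \mathrm{poly}(r)\|f\|_2$ for all $f$ supported in the ball of radius $r$.

**Theorem.** *There is $n_0$ such that the following hold for $G=B(m,n)$, for all finite $m\ge2$ and all odd $n\ge n_0$.*

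**(A)** *The asymptotic dimension and the Assouad–Nagata dimension of $G$ both equal $2$.*

**(B)** *$G$ has rapid decay.*

**(C)** *The Baum–Connes assembly map $K_*^{\rm top}(G)\to K_*(C_r^*G)$ is an isomorphism.*

Part (A) shows that amenability is needed in [EM]. It also implies that $G$ has property A [HR]. Hence $G$ is exact [Oz], embeds coarsely in Hilbert space [Yu], and has injective assembly map with all separable coefficients [Hi]. We do not compute $n_0$, and we make no claim about even exponents or surjectivity with coefficients.

### Method

Our argument has features in common with the method of Kharlampovich and Miasnikov [KM], which builds on the coding in [GGO]. A long contact with a relator gives a short description, and the contact can be studied in a rank below that of the relator. We follow them in exploiting the fact that one presentation supports several choices of the small parameters at once.

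In [KM] these ideas show that *random* words have no long contacts. We consider *arbitrary* paths, which may have contacts at every scale. A long contact determines its relator cycle (§3), and two long paths with close endpoints can only be separated by such a cycle (§4). This lets us merge nearby geodesics into at most two (§5), which gives the dimension bound (§6). It also lets us describe a point on a quasigeodesic by boundedly many bits per scale, which gives rapid decay (§7). Part (C) follows by pulling Banach algebra norms back to hyperbolic groups (§8).

## 2. Facts about Olshanskii's presentation

We use the graded presentation of [Ol, §18]. The group $G(0)$ is free. A nontrivial word is *simple in rank $i$* if it is not conjugate in $G(i)$ to a power of a shorter word or of a period of rank at most $i$. The *periods of rank $i$* form a maximal set of words of length $i$ that are simple in rank $i-1$ and pairwise nonconjugate in $G(i-1)$, even up to inversion. Adding the relations $A^n=1$ for these periods gives $G(i)$. The limit is $G$, and there are infinitely many periods.

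Diagrams are disc diagrams with the usual $0$-refinement, and "cell" means a cell of positive rank. Every relation has a reduced diagram, and subdiagrams of reduced diagrams are reduced. A path in a graph or diagram is *$2$-geodesic* if each subpath is at most twice as long as the distance between its endpoints.

A *contiguity subdiagram* of a cell $\Pi$ to a boundary section $q$ omits $\Pi$ and has contour $s_1q_1s_2q_2$. Its *arcs* are $q_1\subset\partial\Pi$ and $q_2\subset q$, its *side arcs* are $s_1,s_2$, and its *degree* is $|q_1|/|\partial\Pi|$.

The parameters $\beta\gg\gamma\gg\varepsilon\gg\zeta$ are chosen in this order, each as small as we like. The facts below then hold for all sufficiently large odd $n$. The presentation does not depend on the parameters, so we may use finitely many different choices. We always assume
$$\beta\le10^{-4},\qquad \gamma+2000\zeta<\beta,\qquad 32/n<\beta .$$
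Numbers in brackets refer to [Ol], where Lemma 19.4 shows that Chapter 5 applies to reduced diagrams. Facts (O1)–(O3) are restated in [GGO, §4], and a version of (O6) is [KM, Lemma 6.4].

**(O1)** [Corollary 17.1] If a reduced diagram $\Delta$ contains a cell $\Pi$, then $|\partial\Delta|>(1-\beta)|\partial\Pi|$.

**(O2)** [Lemmas 15.3, 15.4] In a reduced diagram, a contiguity subdiagram of degree $\psi$ satisfies $|s_i|<\zeta|\partial\Pi|$ and $|q_2|>(\psi-2\beta)|\partial\Pi|$.

**(O3)** [Corollary 16.1] Suppose a reduced diagram has a cell and its contour is divided into at most four sections. Then some cell has disjoint contiguity subdiagrams to these sections, at most one to each, of total degree greater than $1-\gamma$.

**(O4)** [Lemma 15.1, Theorem 17.1] Let $\Gamma$ be a subdiagram of a reduced diagram, and let $q$ be a section of $\partial\Gamma$ lying on a cell $\Pi$ not in $\Gamma$. Then $q$ is smooth of the rank of $\Pi$. In particular, $q$ is $2$-geodesic in $\Gamma$, and every contiguity subdiagram of degree at least $\varepsilon$ of a cell of $\Gamma$ to $q$ has its arc on $q$ shorter than $2|\partial\Pi|/n$.

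**(O5)** [Lemma 19.5, Theorem 17.1] If $A$ is simple in rank $i$ and an $A$-periodic word $W$ equals $V$ in $G(i)$, then $|V|\ge(1-\beta)|W|$.

**(O6)** [Lemma 19.2] Let a reduced diagram over $G(i)$ have contour $s_1q_1s_2q_2$, where the label of $q_k$ is periodic with period $A_k$ simple in rank $i$. Suppose
$$|q_1|\ge(1+\gamma)|A_1|,\qquad |q_2|\ge\varepsilon n|A_2|,\qquad |s_1|,|s_2|<\zeta n\min(|A_1|,|A_2|).$$
Then $A_1$ is conjugate to $A_2^{\pm1}$ in $G(i)$. If $A_1\equiv A_2^{\pm1}$, then $q_1,q_2$ are compatible: a path with label trivial in $G(i)$ joins a phase vertex of one to a phase vertex of the other.

Let $X$ be the Cayley graph of $G$, with metric $d$. For a period $A$ and a coset $g\langle A\rangle$, the closed path labelled $A^n$ starting at $g$ is called a *circuit*. Its length is $|C|=n|A|$, and its phase vertices are the elements of the coset. We map diagrams to $X$ by their labels, so that cell boundaries go to circuits.

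The last fact is used only for the lower bound in (A).

**(O7)** [Lemma 18.2 and §32; see also [AO]] The presentation is aspherical, and its relation module is $\bigoplus_A\mathbb Z[G/\langle A\rangle]$. That is, the circuits form a basis of the group of finite $1$-cycles of $X$.

## 3. A long contact determines its circuit

**Lemma 3.1.** *The shorter arc of a circuit $C$ between vertices $x,y$ has length at most $2d(x,y)$.*

*Proof.* Let $A$ be the period and $\alpha$ the arc. Suppose first that $|\alpha|\le0.4|C|$. By (O1), a reduced diagram bounded by $\alpha$ and a geodesic has rank less than $|A|$. So (O5) gives $d(x,y)\ge(1-\beta)|\alpha|$.

If $0.4|C|<|\alpha|\le0.5|C|$, apply this to an initial subarc:
$$d(x,y)\ge(1-\beta)(0.4|C|-1)-(0.1|C|+1)\ge|C|/4.\qquad\square$$

**Lemma 3.2.** *For every $\mu\in(0,1)$ there is $\nu=\nu(\mu)\in(0,\mu/4]$ such that the following holds for all large odd $n$ and all $P>0$. If a geodesic of length at least $\mu P$ lies within $\nu P$ of each of two circuits $C,C'$ of length at most $P$, then $C=C'$.*

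*Proof.* Choose the parameters with $\varepsilon<\mu/200$, put $\nu=\zeta\mu/4$, and assume $n\ge400/\mu$. Note that $P\ge n$. The diameter of $C$ is at least $\mu P-2\nu P$, so $|C|\ge\mu P$. Likewise $|C'|\ge\mu P$.

Take two vertices of the geodesic at distance between $\mu P/100$ and $\mu P/50$, and nearest vertices to them on $C$ and $C'$. By Lemma 3.1, these bound arcs of $C$ and $C'$ with lengths between $\mu P/200$ and $\mu P/20$. Corresponding endpoints of the two arcs are joined by paths of length at most $2\nu P<\zeta\min(|C|,|C'|)$.

The resulting quadrilateral has perimeter less than $(1-\beta)\mu P$. By (O1), its reduced diagram has rank below both periods, and both periods are simple in that rank. Since $\mu P/200\ge\max(\varepsilon P,2P/n)$, fact (O6) applies.

The periods are therefore conjugate up to inversion below both their ranks. By the definition of periods, they are equal. Compatibility now shows that $C$ and $C'$ share a phase vertex. $\square$

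Given $\lambda>0$, a *run* of a path along a circuit $C$ is a subpath of length at least $|C|/5$ that lies within $\lambda|C|$ of $C$.

**Corollary 3.3.** *If $\lambda\le\nu(1/20)$, a geodesic $q$ has runs along at most $30|q|/s$ circuits of length at least $s$.*

*Proof.* Consider such circuits with length in $[S,2S)$. There are none unless $S\le5|q|$. Two runs starting within $S/10$ of each other overlap in length at least $S/10$. Their circuits then coincide, by Lemma 3.2 with $P=2S$. So there are at most $10|q|/S+1\le15|q|/S$ such circuits. Sum over $S=s,2s,4s,\dots$ $\square$

## 4. What separates two paths

Put $K=1000$. A *frame* is a reduced diagram with contour $pvq^{-1}u^{-1}$, together with a vertex $y$ of $p$, such that:

- $p$ and $q$ are $2$-geodesic in the diagram and have freely reduced labels;
- the lengths $\ell,\ell'$ of the parts of $p$ before and after $y$ satisfy $\ell\ge K|u|$ and $\ell'\ge K|v|$.

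Thus $u$ joins the initial vertices of $p$ and $q$, and $v$ joins their terminal vertices. A *subframe* is a subdiagram that is a frame with the same $y$, and whose sides $p,q$ are subpaths of the original ones.

**Lemma 4.1.** *In any frame, either the image of $y$ in $X$ lies on the image of $q$, or some subframe contains a cell $\Pi$ with the properties below. Here $P=|\partial\Pi|$, and $p,q,u,v$ are the sides of the subframe.*

1. *$\Pi$ has contiguity subdiagrams of degree greater than $0.3$ to $p$ and to $q$. Their arcs $\sigma_p=[a,b]\subset p$ and $\sigma_q=[a',b']\subset q$ are longer than $P/4$.*
2. *The union of $\Pi$ and these two subdiagrams is bounded by $\sigma_p$, $\sigma_q$, a path $f$ from $a$ to $a'$, and a path $f'$ from $b$ to $b'$. At least one of the following holds:*
   - *$f$ is* short*, meaning $|f|<\beta P$;*
   - *$f$ is* anchored*, meaning $|f|\le|u|+3\beta P$ and $a,a'$ are within $\beta P$ of $u$.*

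   *The same holds for $f'$, with $b,b',v$ in place of $a,a',u$.*
3. *The distance along $p$ from $y$ to $\sigma_p$ is at most $K\beta P$.*

*Proof.* Pass to a subframe with the fewest cells.

If it has no cells, map it to the Cayley tree of the free group. There $p$ is geodesic, so $y$ lies on $uqv^{-1}$. If $y$ lies on $u$, then $K|u|\le\ell\le|u|$. Thus $\ell=|u|=0$, and $y$ lies on $q$. The case of $v$ is the same.

Otherwise take a cell $\Pi$ from (O3), with subdiagrams $\Gamma_p,\Gamma_q,\Gamma_u,\Gamma_v$ and degrees $\psi_p,\psi_q,\psi_u,\psi_v$. An absent subdiagram has degree $0$. The gaps between their arcs on $\partial\Pi$ have total length less than $\gamma P$. So a gap together with its two adjacent side arcs is shorter than $\beta P$.

*We claim that $\psi_u,\psi_v\le1/100$.* Suppose $\psi_u>1/100$. Write $u=u_1u_2u_3$, where $u_2$ is the arc of $\Gamma_u$. By (O2), $|u_2|>P/150$.

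If $\Gamma_v$ were present, the endpoints of $p$ would be joined by a path of length at most $|u|+|v|+P$. Then
$$|p|\le302(|u|+|v|)<K(|u|+|v|)\le|p|,$$
which is absurd. So $\Gamma_v$ is absent.

Let $g$ be the gap facing $v$, together with its adjacent side arcs. Form $u'$ from $u_1gu_3$ by omitting $u_1$ if $\Gamma_p$ is present and omitting $u_3$ if $\Gamma_q$ is present. Then $u'$ joins $p$ to $q$, separates $\Pi$ from $v$, and is shorter than $u$.

If $\Gamma_p$ is absent, $u'$ starts where $u$ does. If $\Gamma_p$ is present, then $|u|-|u'|\ge|u_1|+P/200$. Since $p$ is $2$-geodesic, the starting vertex advances along $p$ by at most
$$2(|u_1|+P)<K(|u|-|u'|).$$
In both cases the part between $u'$ and $v$ is a subframe with fewer cells. This contradiction and its mirror image prove the claim.

By (O2) and $2$-geodesicity, $\psi_p-2\beta<2(1-\psi_p+2\zeta)$. Hence $\psi_p<2/3+2\beta$, and the same bound holds for $\psi_q$. Since $\psi_p+\psi_q>0.98-\gamma$, both exceed $0.3$. With (O2), this gives (1).

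If $\Gamma_u$ is absent, $f$ is short. Otherwise $f$ consists of two side arcs, two gaps, and an arc of length $\psi_uP<|u|+2\beta P$. Each of $a,a'$ is then joined to $u$ by a gap and two side arcs, so $f$ is anchored. The same argument applies to $f'$. This gives (2).

Finally, suppose $y$ precedes $a$ by more than $K\beta P$. If $f$ is short, the part between $u$ and $f$ is a subframe with fewer cells. If $f$ is anchored, the part of $p$ before $a$ has length at most $2|u|+2\beta P\le\ell+2\beta P$. Both are impossible. The case where $y$ follows $b$ is symmetric. $\square$

**Lemma 4.2.** *For each contiguity subdiagram in Lemma 4.1(1), the images in $X$ of its two arcs are at Hausdorff distance at most $\beta P$.*

*Proof.* Let $\Gamma$ be the subdiagram and $z$ a vertex of one of its arcs. If $z$ is within $K\zeta P$ of an end of that arc, it is within $(K+1)\zeta P<\beta P$ of the other arc.

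Otherwise $(\Gamma,z)$ is a frame, by (O2) and (O4). Apply Lemma 4.1 to it. Either the image of $z$ lies on the other arc, or we obtain a cell $\pi$ contiguous to both arcs. In the second case (O4) gives $|\partial\pi|/4<2P/n$.

The arcs $\sigma_p,\sigma_q$ belonging to $\pi$ have length at most $2|\partial\pi|$, by $2$-geodesicity, and their ends are within $|\partial\pi|$ of each other. So $z$ is within $4|\partial\pi|<32P/n<\beta P$ of the other arc. $\square$

The next proposition contains everything else we need from diagrams.

**Proposition 4.3.** *For every $\lambda>0$, the following hold for all large odd $n$.*

**(a)** *Let $p,q$ be $2$-geodesics in $X$ and let $y$ be a vertex of $p$. Suppose the parts of $p$ before and after $y$ have lengths at least $Kd(p_-,q_-)$ and $Kd(p_+,q_+)$, respectively. Then either $y\in q$, or $q$ has a run along a circuit $C$ with $d(y,C)\le\lambda|C|$.*

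**(b)** *Fix $o\in G$, and call $h=d(o,\cdot)$ the height. Let $p,q$ be geodesics to $o$ from vertices $x,x'$ of height $t+\ell_0$, where $t\ge0$ and $\ell_0\ge Kd(x,x')$. Let $y,y'$ be their vertices of height $t$, and suppose $e=d(y,y')>0$. Then there is a circuit $C$ such that:*

- **(b1)** *each of $p,q$ has a run along $C$ containing all its vertices with height in $[t-e/3,t]$;*
- **(b2)** *every vertex $z$ of $C$ satisfies*
$$d(z,\{y,y'\})\le2|h(z)-t|+\lambda|C|,\qquad h(z)\le t+2\ell_0+\lambda|C|.$$

*Proof.* Join corresponding endpoints of $p$ and $q$ by geodesics, fill with a reduced diagram, and apply Lemma 4.1. In (b), the alternative $y\in q$ is excluded because $e>0$.

Let $C$ be the image of $\partial\Pi$ and put $\eta=\beta|C|$. Constants in $O(\eta)$ are absolute, so these errors are below $\lambda|C|$ once $\beta$ is small enough. Part (a) follows from Lemma 4.1(1), Lemma 4.1(3) and Lemma 4.2.

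For (b), let $u,v,\ell,\ell'$ refer to the subframe, so that $\ell\le\ell_0$. Vertices of $u$ have height at least $t+\ell-|u|\ge t$. Vertices of $v$ have height at most $t-\ell'+|v|\le t$.

*Proof of (b1).* By Lemma 4.1(3), $h(a)\ge t-O(\eta)$ and $h(b)\le t+O(\eta)$. The vertex $a'$ is within $\eta$ of $a$ or of $u$, so also $h(a')\ge t-O(\eta)$.

If $f'$ is short, then
$$e\le|t-h(b)|+\eta+|t-h(b')|\le2(t-h(b))+O(\eta).$$
If $f'$ is anchored, then $h(b),h(b')\le t-(\ell'-|v|)+\eta$, while
$$e\le2(\ell'+|v|)\le3(\ell'-|v|).$$
In both cases $h(b),h(b')\le t-e/3+O(\eta)$. By Lemma 4.2, extending $\sigma_p$ and $\sigma_q$ by $O(\eta)$ gives the required runs.

*Proof of (b2).* A vertex $z$ of $C$ lies on one of the two contiguity arcs, on $f$, or on $f'$. Unless it lies on an anchored path, it is within $O(\eta)$ of a vertex of $p$ or $q$. Both inequalities then follow, because height changes at unit speed along $p$ and $q$.

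Suppose $z$ lies on an anchored $f$. It is then within $2|u|+O(\eta)$ of the vertex of $p$ of height $t+\ell$. Hence
$$|h(z)-t-\ell|\le2|u|+O(\eta),\qquad d(z,y)\le\ell+2|u|+O(\eta).$$
Since $K|u|\le\ell\le\ell_0$, both inequalities follow. For an anchored $f'$, use the vertex of height $t-\ell'$ in the same way. $\square$

## 5. Merging geodesics

Fix $o\in G$, a geodesic spanning tree rooted at $o$, and a well-ordering of $G$. Let $p_x$ be the tree path from $x$ to $o$.

We construct maps that move points down the tree and occasionally make a small jump to a canonical point near a circuit. A cluster of points will either shrink, or be split by a circuit and sent to two canonical points. This can fail near the highest point of a much longer circuit. We therefore make two attempts at each scale, and show that two failures force a failure at the next scale.

### Constants

Put
$$M=100K,\quad Q=2(M+1),\quad \kappa_1=11Q^2,\quad \kappa_2=75\kappa_1^2,\quad \Lambda=(5\kappa_2)^5,$$
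$$\mu=\frac1{4\Lambda Q^2},\qquad \nu_1=\nu(\mu),\qquad \lambda=\nu(\nu_1/7).$$
These are absolute constants. Take $n$ large enough for Proposition 4.3 with this $\lambda$, and for Lemma 3.2 with $\mu$ and with $\nu_1/7$. Assume also $n\ge42/\nu_1$. For $j\ge0$ put
$$L_j=Q^j,\qquad s_j=5Q^{j-1},\qquad w_j=\tfrac12Q^{j-2},\qquad P_j=\Lambda L_j.$$
Then $\mu P_j=w_j/2$ and $8\lambda P_j\le w_j$.

### The maps

Let $j\ge1$ and $h(y)\ge w_j$. Say that $y$ is *marked* by a circuit $C$ if $|C|\le P_j$ and the initial segment of $p_y$ of length $\lfloor w_j\rfloor$ lies within $\lambda P_j$ of $C$. In that case $P_j\ge n$, so $\lfloor w_j\rfloor\ge\mu P_j$. By Lemma 3.2, at most one circuit marks $y$.

If $y$ is marked by $C$, let $J_j(y)$ be the least element of the nonempty set
$$\{z:\ h(z)=h(y),\ d(z,C)\le\lambda P_j,\ d(z,y)\le w_j\}.\tag{1}$$
If $y$ is unmarked, put $J_j(y)=y$.

Define $F_j$ on vertices of height at least $L_j$ recursively. The map $F_0$ takes one step down the tree. For $j\ge1$, the map $F_j$ performs the following *round* twice:

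> descend $ML_{j-1}$ steps in the tree, then apply $J_j$, then apply $F_{j-1}$.

By induction, $F_j$ lowers height by exactly $L_j$, and the total length of its moves is at most $2L_j$.

Let $Y$ be a set of vertices of height $t$. A *$j$-obstruction* for $Y$ is a circuit $C$ with $|C|>P_j$, together with a vertex $z$, such that $p_z$ begins with a run along $C$ and
$$d(z,Y)\le30KL_j,\qquad \max_C h\le t+30KL_j+\lambda|C|.$$

**Lemma 5.1.** *Let $Y$ be a set of vertices of height $t\ge L_j$ with $\operatorname{diam}Y\le s_j$. If $Y$ has no $j$-obstruction, then $|F_j(Y)|\le2$.*

*Proof.* We induct on $j$. The case $j=0$ holds because $s_0<1$. Let $j\ge1$ and suppose $|F_j(Y)|>2$.

We will use the following observation twice.

$(*)$ Suppose Proposition 4.3(b) is applied to $p_x,p_{x'}$, where $h(x)\le t$, $d(x,Y)\le9L_j$ and $\ell_0\le21KL_j$. Then the resulting circuit has length at most $P_j$.

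Indeed, by (b1) and (b2), a longer circuit and the first vertex of its run on $p_x$ would form a $j$-obstruction.

**Step 1: in both rounds, the set passed to $F_{j-1}$ has diameter at most $s_{j-1}$.**

Suppose a round starts with a set of diameter at most $s_j$. Let $W$ be its image after the descent, and suppose $\operatorname{diam}W>6w_j$.

Since $ML_{j-1}\ge Ks_j$, Proposition 4.3(b) applies to any two distinct points of $W$. By (b1) and $(*)$, two points at distance greater than $3w_j$ are both marked by the resulting circuit.

Choose $y,y'\in W$ with $d(y,y')>6w_j$, and let $C$ be their circuit. Every point of $W$ is farther than $3w_j$ from $y$ or from $y'$. Marking circuits are unique, so all of $W$ is marked by $C$.

By (b2), every vertex of height $h(y)$ within $\lambda P_j$ of $C$ is within $4\lambda P_j\le w_j/2$ of $y$ or $y'$. These vertices thus form two sets, each of diameter at most $w_j$, at distance greater than $w_j$ from each other. For each point of $W$, the set (1) is one of these two sets. Hence $|J_j(W)|\le2$, contradicting $|F_j(Y)|>2$.

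So $\operatorname{diam}W\le6w_j$, and $\operatorname{diam}J_j(W)\le8w_j\le s_{j-1}$. The output of the round has diameter at most $s_{j-1}+4L_{j-1}\le s_j$. The argument therefore applies to both rounds.

**Step 2: the two rounds give distinct circuits.**

Let $Y_1,Y_2$ be the sets passed to $F_{j-1}$. Their heights satisfy $t_1-t_2=(M+1)L_{j-1}$. Each $F_{j-1}(Y_i)$ has more than two points, since $F_j(Y)$ is an image of it. By induction, $Y_i$ has a $(j-1)$-obstruction $(C_i,z_i)$.

We have $d(z_i,Y)\le30KL_{j-1}+2L_j\le3L_j$. So $(C_i,z_i)$ satisfies every condition for a $j$-obstruction for $Y$ except possibly the one on length. Hence
$$P_{j-1}<|C_i|\le P_j .$$
Since $z_i$ is within $\lambda P_j$ of $C_i$, the number $\max_{C_i}h$ differs from $t_i$ by at most $(30K+1)L_{j-1}$. As $M+1>2(30K+1)$, we conclude that $C_1\ne C_2$.

**Step 3: the two circuits coincide.**

The run of $p_{z_i}$ along $C_i$ is longer than $P_{j-1}/5\ge40KL_j$. It therefore passes through every height from $t-3L_j$ down to $t-30KL_j$. Let $x_i$ be its vertex of height $t-3L_j$. Then $d(x_i,Y)\le9L_j$ and $d(x_1,x_2)\le20L_j$.

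For $20KL_j\le\ell_0\le(20K+1)L_j$, let $e(\ell_0)$ be the distance between the vertices reached after $\ell_0$ steps along $p_{x_1}$ and $p_{x_2}$.

Suppose all these distances are at most $\nu_1P_j/2$. Then a segment of $p_{x_1}$ of length $L_j\ge\mu P_j$ lies within $\nu_1P_j$ of both $C_1$ and $C_2$. Lemma 3.2 gives $C_1=C_2$.

Otherwise some $e(\ell_0)$ exceeds $\nu_1P_j/2$. Proposition 4.3(b) gives a circuit $C$, and $|C|\le P_j$ by $(*)$. By (b1), the next $\lfloor\nu_1P_j/6\rfloor$ edges of $p_{x_i}$ lie within $\lambda P_j$ of $C$. They also lie within $\lambda P_j$ of $C_i$, because $\nu_1P_j\le L_j$. Since $P_j\ge n\ge42/\nu_1$, there are at least $\nu_1P_j/7$ of these edges. Lemma 3.2 and the choice of $\lambda$ give $C_1=C=C_2$.

Both cases contradict Step 2. $\square$

## 6. Proof of (A)

Obstructions are absent when the distance to $o$ is at most a fixed large multiple of the scale. We first colour balls of that size, and then glue the colourings. The gluing arguments are variants of the union and Hurewicz theorems of [BDLM]. Throughout, $r$ is a positive integer.

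**Lemma 6.1.** *Let $\kappa\ge1$ and $r_k=(5\kappa)^{k-1}r$. Suppose the $r_k$-components of $A_k$ have diameter at most $\kappa r_k$, for $k=1,\dots,N$. Then the $r$-components of $A_1\cup\dots\cup A_N$ have diameter at most $3\kappa r_N\le(5\kappa)^Nr$.*

*Proof.* We induct on $N$; the case $N=1$ is clear. Components missing $A_N$ are covered by the induction hypothesis. Along an $r$-chain, successive points of $A_N$ are at distance at most $3\kappa r_{N-1}+2r\le r_N$. So a component meeting $A_N$ lies within $r_N$ of a single $r_N$-component of $A_N$. $\square$

**Lemma 6.2.** *Let $0\le t\le\Lambda r$ be an integer. The annulus $\mathcal A=\{t\le h<t+r\}$ has subsets $E_1,E_2,E_3$ whose $r$-components have diameter at most $\kappa_1r$, such that each point of $\mathcal A$ lies in at least two of them.*

*Proof.* We first find a map $\phi$ on $\mathcal A$ with fibres of diameter at most $10Q^2r$ that takes at most two values on each ball of radius $4r$ in $\mathcal A$.

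Choose $j$ with $2Qr\le L_j<2Q^2r$. If $t<L_j$, take $\phi$ constant. Otherwise let $\phi$ descend the tree to height $t$ and then apply $F_j$. This moves points by at most $5Q^2r$, which bounds the fibres.

A ball of radius $4r$ descends to a set $Y$ of diameter at most $10r\le s_j$. A $j$-obstruction $(C,z)$ for $Y$ would give
$$P_j/5<h(z)\le\Lambda r+30KL_j<P_j/5.$$
So there is none, and Lemma 5.1 gives $|F_j(Y)|\le2$.

Let $\delta(x)\in(0,\infty]$ be the distance from $x$ to the points of $\mathcal A$ with a different value of $\phi$. Put
$$E_i=\{x\in\mathcal A:\ \delta(x)\notin(ir,(i+1)r]\},\qquad i=1,2,3.$$
Each point is omitted from at most one $E_i$.

Let $x,x'\in E_i$ with $d(x,x')\le r$. If $\delta(x)>(i+1)r$, then $\phi(x')=\phi(x)$ and $\delta(x')>ir$, hence $\delta(x')>(i+1)r$. So an $r$-component of $E_i$ either lies in a fibre, or satisfies $\delta\le3r$ throughout.

In the second case, $\phi$ takes the same two values on the balls of radii $3r$ and $4r$ about any point of the component. This pair of values is therefore constant along the component. So the component lies within $3r$ of a fibre. In both cases its diameter is at most $10Q^2r+6r\le\kappa_1r$. $\square$

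**Lemma 6.3.** *Every ball of radius at most $\Lambda r$ has a $3$-colouring whose monochromatic $r$-components have diameter at most $\kappa_2r$.*

*Proof.* Take the centre as $o$, and cut the ball into annuli $\{3kr\le h<3(k+1)r\}$. Apply Lemma 6.2 at scale $3r$ for even $k$ and at scale $15\kappa_1r$ for odd $k$, restricting the resulting sets to these annuli.

Give $x$ a colour $i$ such that $x$ lies in the set $E_i$ of its annulus and $\lfloor h(x)/r\rfloor\not\equiv i\pmod 3$. Each condition excludes at most one colour, so this is possible.

The heights in a monochromatic $r$-component lie among $2r$ consecutive integers. The component therefore meets at most two annuli, one even and one odd. Lemma 6.1 bounds its diameter by $(5\kappa_1)^2\cdot3r=\kappa_2r$. $\square$

**The upper bound.** Put $D=(5\kappa_2)^3$, and let $\Omega\subset G$ be finite. We show by downward induction on $r$ that $\Omega$ has a $3$-colouring whose monochromatic $r$-components have diameter at most $Dr$. This is clear for $r\ge\operatorname{diam}\Omega$.

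Put $r_k=(5\kappa_2)^{k-1}r$. Let $\Omega_1,\Omega_2,\Omega_3$ be the colour classes given by the induction hypothesis at scale $r_3$. Each $r_3$-component of $\Omega_k$ lies in a ball of radius $Dr_3=\Lambda r\le\Lambda r_k$. Recolour it by Lemma 6.3 at scale $r_k$.

Since $r_k\le r_3$, the part of each new colour class inside $\Omega_k$ has $r_k$-components of diameter at most $\kappa_2r_k$. By Lemma 6.1, the $r$-components of each new colour class have diameter at most $Dr$. This completes the induction.

Any failure of the bound is witnessed by a finite chain, so compactness gives such a colouring of all of $G$. Thus the Assouad–Nagata dimension of $G$ is at most $2$.

**The lower bound.** Choose $mn+1$ periods. Let $\mathcal S$ be the set of their circuits, and let $r$ bound the lengths of these circuits. Sending a circuit to its $1$-cycle defines a bounded equivariant map
$$\partial:\ell^2(\mathcal S)\to\ell^2(\text{edges of }X).$$
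The source has von Neumann dimension $(mn+1)/n$, and the target has dimension $m$. So there is $\xi\ne0$ with $\partial\xi=0$.

Suppose $G$ has asymptotic dimension at most $1$. Then the monochromatic $r$-components of some $2$-colouring partition $G$ into uniformly bounded blocks. Each circuit in $\mathcal S$ meets at most two blocks.

Choose a base vertex in each block. Let $\tau_x$ be a geodesic from $x$ to the base vertex of its block $U_x$. Choose geodesic $1$-chains $g(U,U')=-g(U',U)$ between base vertices. For an edge $e$ from $x$ to $x'$, put
$$\omega(e)=e+\tau_{x'}-g(U_x,U_{x'})-\tau_x.$$
This is a cycle supported uniformly close to $e$. Extend $\omega$ linearly. A circuit $C\in\mathcal S$ crosses between its blocks equally often in both directions, so $\omega(C)=C$.

Fix $C_0\in\mathcal S$. Using (O7), let $\theta(e)$ be the coefficient of $C_0$ in $\omega(e)$. The cycles supported in a fixed ball involve only finitely many circuits, and circuits have finite stabilizers. Hence $\theta$ is finitely supported. For $C\in\mathcal S$, the value $\theta(C)$ is $1$ if $C=C_0$ and $0$ otherwise. Therefore
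$$\xi(C_0)=\theta(\partial\xi)=0.$$
Since $C_0$ was arbitrary, $\xi=0$, a contradiction. Asymptotic dimension is at most Assouad–Nagata dimension, so (A) follows. $\square$

## 7. Proof of (B)

Let $I(x,y)$ be the set of vertices lying on $2$-geodesics from $x$ to $y$. We describe each of its elements using $O(\log(2+d(x,y)))$ bits.

**Lemma 7.1.** *There is an increasing polynomial $V$ with $|I(x,y)|\le V(d(x,y))$ for all $x,y$.*

*Proof.* In this proof take $\lambda=\min\{\nu(1/20),1/(100K)\}$. Let $z=p(i)$ lie on a $2$-geodesic $p$ from $x$ to $y$. Extend the parametrization of $p$ to $\mathbb Z$ by making it constant beyond each end, and put
$$a_j=p(i-2K2^j),\qquad b_j=p(i+2K2^j).$$
A *description at scale $j$* is a pair $(a_j',b_j')$ such that:

- $d(a_j,a'_j)\le2^j$ and $d(b_j,b'_j)\le2^j$;
- $a'_j=x$ if $a_j=x$, and $b'_j=y$ if $b_j=y$.

The pair $(x,y)$ is a description at scale $j_0=\lceil\log_2(1+d(x,y))\rceil$.

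Given a description at scale $j\ge1$, fix a geodesic $q$ from $a'_j$ to $b'_j$, depending only on this pair. Its length is at most $5K2^j$. Proposition 4.3(a) applies to the subpath of $p$ from $a_j$ to $b_j$, the path $q$, and each of the vertices $a_{j-1},b_{j-1}$. Indeed, on each side either the endpoints of the two paths agree, or the vertex is at least $K2^j$ from the end of the subpath.

So each of these two vertices lies on $q$, or within $\lambda|C|$ of a circuit $C$ along which $q$ has a run. Such a circuit has $|C|\le25K2^j$, so $\lambda|C|\le2^{j-2}$. If $|C|<2^{j-2}$, the vertex is within $2^{j-2}$ of $q$. By Corollary 3.3, there are at most $600K$ remaining circuits.

Each of these circuits, and $q$ itself, has a $2^{j-2}$-dense set of at most $100K+1$ vertices. Hence a description at scale $j-1$ can be chosen from these vertices together with $x$ and $y$. This is one of at most $N$ pairs determined by $x,y,a'_j,b'_j$, where $N$ is an absolute constant.

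There are thus at most $N^{j_0}$ possibilities for $a'_0$, and $d(z,a'_0)\le2K+1$. This gives a polynomial bound. $\square$

**Lemma 7.2.** *For all $x_1,x_2,x_3$, the set $I(x_1,x_2)\cap I(x_2,x_3)\cap I(x_1,x_3)$ is nonempty.*

*Proof.* Let $z$ minimize $\sum_i d(z,x_i)$, and choose geodesics from $z$ to each $x_i$. Let $u,v$ lie on the first two of them, at distances $s,t$ from $z$. Replacing $z$ by $u$ increases the sum by at most
$$-s+(d(u,v)-t)+s.$$
By minimality $d(u,v)\ge t$, and symmetrically $d(u,v)\ge s$. So $s+t\le2d(u,v)$. Thus any two of the three geodesics form a $2$-geodesic through $z$. $\square$

**Functions with comparable supports.** We use the standard centroid argument; see [Sa]. Let $\xi,f\ge0$ be supported in the ball of radius $R$ about $1$, and put $k=\xi*f$. For a function $\varphi$ on $G$, define a matrix
$$\widehat\varphi(u,v)=\varphi(u^{-1}v)\,\mathbf 1[1\in I(u,v)].$$
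Its squared Hilbert–Schmidt norm is $\sum_a\varphi(a)^2|I(1,a)|$.

By Lemma 7.2, each triple $(1,a,ab)$ has a left translate $(u,v,w)$ for which all three sets $I$ contain $1$. Different pairs $(a,b)$ give different translates. By Cauchy–Schwarz and Lemma 7.1,
$$\|k\|_2^2=\sum_{a,b}\xi(a)f(b)k(ab)\le\sum_{u,v,w}\widehat\xi(u,v)\widehat f(v,w)\widehat k(u,w)\le V(2R)^{3/2}\|\xi\|_2\|f\|_2\|k\|_2 .$$
Hence
$$\|\xi*f\|_2\le V(2R)^{3/2}\|\xi\|_2\|f\|_2.\tag{2}$$
Taking absolute values extends (2) to complex functions. By left translation, $\xi$ may be supported in any set of diameter at most $R$.

**Arbitrary supports.** We use (A) to localize the operator norm, as in [CTWY]. Let $f$ be supported in the ball of radius $r\ge1$, and let $\xi\in\ell^2G$. Colour $G$ in three colours so that the monochromatic $2r$-components have diameter at most $2Dr$. Let $\xi_U$ be the restriction of $\xi$ to a component $U$.

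For components of one colour, the functions $\xi_U*f$ have disjoint supports. Applying (2) to each and summing over the three colours gives
$$\|\xi*f\|_2\le\sqrt3\,V(4Dr)^{3/2}\|\xi\|_2\|f\|_2.$$
This proves (B). $\square$

## 8. Proof of (C)

The group $B(m,n)$ is the direct limit of a sequence of epimorphisms of hyperbolic groups; see [Co]. So (C) follows from (B) and the next proposition. The proposition also removes the injectivity-radius hypothesis from [AF, Theorem D].

**Proposition 8.1.** *Let $G$ be the direct limit of a sequence of epimorphisms $H_1\to H_2\to\cdots$ of hyperbolic groups. If $G$ has rapid decay, then its Baum–Connes assembly map is an isomorphism.*

An *unconditional completion* of $\mathbb CH$ is its completion in a submultiplicative norm such that $|f|\le|f'|$ pointwise implies $\|f\|\le\|f'\|$. We use three known results.

**(K1)** If $H$ is hyperbolic, the assembly map from $K_*^{\rm top}(H)$ to the $K$-theory of any unconditional completion is an isomorphism [L1, Théorème 0.0.2], [MY]. These maps are compatible with continuous homomorphisms between completions that extend the identity of $\mathbb CH$. Every such homomorphism therefore induces an isomorphism in $K$-theory.

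**(K2)** If $G$ is a direct limit of hyperbolic groups, the Bost assembly map $K_*^{\rm top}(G)\to K_*(\ell^1G)$ is an isomorphism. Its composite with $K_*(\ell^1G)\to K_*(C_r^*G)$ is the Baum–Connes map [BEL].

**(K3)** If $G$ has rapid decay, then for large $s$ a constant multiple of the norm $\big(\sum_g|f(g)|^2(1+|g|)^{2s}\big)^{1/2}$ defines an unconditional completion $H^s(G)$. Its inclusion in $C_r^*G$ induces an isomorphism in $K$-theory [L2, Proposition 1.2].

*Proof of Proposition 8.1.* Write $\pi_i:\mathbb CH_i\to\mathbb CG$ and $\pi_{ij}:\mathbb CH_i\to\mathbb CH_j$ for the natural maps. Given an unconditional completion $\mathcal B$ of $\mathbb CG$, put
$$\|f\|_i=\big\|\pi_i(|f|)\big\|_{\mathcal B}\qquad(f\in\mathbb CH_i).$$
This norm is monotone in $|f|$. It is submultiplicative because $|f*f'|\le|f|*|f'|$. So it defines an unconditional completion $\mathcal B_i$ of $\mathbb CH_i$.

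Since $|\pi_{ij}f|\le\pi_{ij}|f|$, the maps $\mathcal B_i\to\mathcal B_j$ are contractive, and so are the maps $\mathcal B_i\to\mathcal B$. For fixed $f\in\mathbb CH_i$ and large $j$, the support of $\pi_{ij}f$ maps injectively to $G$. Then $\|\pi_{ij}f\|_j=\|\pi_if\|_{\mathcal B}$. Thus $\mathcal B$ is the Banach algebra direct limit of the $\mathcal B_i$, and continuity of $K$-theory gives
$$K_*(\mathcal B)=\varinjlim K_*(\mathcal B_i).$$

Now let $\mathcal B\to\mathcal B'$ be a contractive map of unconditional completions extending the identity of $\mathbb CG$. It is the limit of the corresponding maps $\mathcal B_i\to\mathcal B'_i$. By (K1), it induces an isomorphism in $K$-theory.

Apply this to the completion $\mathcal B$ in the maximum of the $\ell^1$ and $H^s$ norms. Both $\mathcal B\to\ell^1G$ and $\mathcal B\to H^s(G)$ induce isomorphisms, and their composites to $C_r^*G$ agree. By (K3), the map $K_*(\ell^1G)\to K_*(C_r^*G)$ is therefore an isomorphism. Now (K2) completes the proof. $\square$
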